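\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{algorithm,algorithmic}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{algorithm}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\thin}{\textsc{Thin}}
\newcommand{\settle}{\textsc{Settle}}

\begin{document}
\title{Privately Releasing Marginals Below the Square-Root Barrier\\ via Local Inclusion--Exclusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A database holds $n$ records, each with $d$ binary attributes. A $k$-way marginal counts the records that match a given pattern on $k$ of the attributes. We ask for a differentially private synopsis that answers every such query to within $0.01n$.

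The fastest known mechanism approximates each query by a polynomial of degree $O(\sqrt k)$, and needs time and database size $\exp(O(\sqrt k\log d))$. No fixed family of linear measurements can lower the exponent $\sqrt k$. We show that measurements adapted to the data can. For every $\gamma>\sqrt2-1\approx0.414$ we give a mechanism with time and database size $\exp(k^{\gamma}\log^{O(1)}d)$. For the family of all $3^d$ marginals we obtain $\exp(O(d^{0.233}))$ in place of $\exp(\tO(\sqrt d))$. The same bounds hold for agnostically learning conjunctions under arbitrary distributions.

Our main tool is a truncated inclusion--exclusion formula that sets aside the attributes correlated with each term and treats them recursively. A reweighting procedure splits the database into parts in which there are few such attributes.
\end{abstract}

\section{Introduction}

Marginals, or contingency tables, are among the most common summaries of categorical data. When the records describe people, we would like to publish them under differential privacy~\cite{DMNS}. In this work a database consists of $n$ records from $\{-1,1\}^d$. A $k$-way marginal is given by a set $S$ of at most $k$ attributes and a pattern $\beta\in\{-1,1\}^S$, and its answer is the number of records that agree with $\beta$ on $S$. A mechanism outputs a synopsis from which each answer can be estimated. We require error at most $\alpha n$ on all queries simultaneously.

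Privacy alone is not an obstacle. A database of size polynomial in $d$ and $1/\alpha$ suffices for all marginals~\cite{BLR,HR}. However, the mechanisms that achieve this run in time exponential in $d$.

Two approaches give faster mechanisms. Dwork, Nikolov and Talwar~\cite{DNT} use convex relaxations to answer $k$-way marginals in time polynomial in $d^k$, once $n$ is about $d^{\lceil k/2\rceil/2}\alpha^{-2}$. They ask how much further efficient mechanisms can go. Thaler, Ullman and Vadhan~\cite{TUV} replace each query by a polynomial of degree $O(\sqrt k)$ and release noisy averages of the monomials. For constant $\alpha$ this takes time and database size $d^{O(\sqrt k)}$. To our knowledge, that has remained the best running time since 2012.

There is a reason why the exponent $\sqrt k$ has not moved. Any linear space of functions that approximates all $k$-way marginals on all records has dimension $2^{\Omega(\sqrt k)}$~\cite{Razborov,KSh}. We get past this barrier by choosing the space privately, as a function of the data.

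\begin{theorem}\label{thm:kway}
Fix $\gamma>\sqrt2-1$ with $\gamma\le 1$. For all $k\le d$ and $\alpha\le1/4$ there is
\[
M=\exp\!\big(k^{\gamma}\,\log^{1-\gamma}(1/\alpha)\,\log^{O(1)}d\big)
\]
such that, for $n\ge M/\eps$, an $\eps$-differentially private mechanism outputs a synopsis in time $nM$. Any $k$-way marginal can be estimated from the synopsis in time $M$. With probability $0.99$, all the estimates have error at most $\alpha n$.
\end{theorem}

For constant $\alpha$ this improves on~\cite{TUV} as soon as $k$ exceeds a fixed power of $\log d$. For marginals of unrestricted width we do better still.

\begin{theorem}\label{thm:all}
For every constant $\alpha>0$, the conclusion of Theorem~\ref{thm:kway} holds for all $3^d$ marginals with $M=\exp(O(d^{0.233}))$.
\end{theorem}

Both theorems come from constructing a linear space that approximates every conjunction under a given distribution. They therefore yield learning algorithms as well.

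\begin{theorem}\label{thm:learn}
Fix $\gamma>\sqrt2-1$. The following hold for every distribution on $\{-1,1\}^d$.
\begin{enumerate}
\item Conjunctions of at most $k$ literals can be agnostically learned to excess error $\alpha$ in time $\exp(k^\gamma\log^{O(1)}(d/\alpha))$.
\item DNF formulas with $r$ terms of width $k$ can be PAC learned to error $\alpha$ in time $\exp(k^\gamma\log^{O(1)}(dr/\alpha))$.
\item For constant $\alpha$, arbitrary conjunctions can be agnostically learned to excess error $\alpha$ in time $\exp(O(d^{0.233}))$.
\end{enumerate}
\end{theorem}

For constant error, the earlier published bounds for these three problems are $d^{O(\sqrt k)}$~\cite{KKMS}, $d^{O(\sqrt k\log r)}$~\cite{KS} and $2^{\tO(d^{1/3})}$~\cite{DKR,CPS}.

\subsection{Techniques}

View a record as the set $X$ of literals that it falsifies, and a query as a set $J$ of literals. The record is counted exactly when $X\cap J=\emptyset$. If the events $l\in X$ were independent, with $\E|X\cap J|$ small, then a few levels of inclusion--exclusion would approximate this condition well. The difficulty is that the events can come in large clusters, on which the truncated formula is huge.

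We therefore expand only over elements that are not strongly correlated with the current term. For a set $K$, let $N(K)$ consist of the elements that are likely to lie in $X$ given that $K\subseteq X$. The term of $K$ keeps an unexpanded factor, which asks that $X$ avoid a subset of $J\cap N(K)$. The resulting series converges as it would under independence. Each unexpanded factor is a smaller instance of the original problem.

For this to help, the sets $J\cap N(K)$ must be small. We split the records into $\exp(\tO(B))$ cells, where $B$ is a budget. In the cells relevant to $J$, we have $\E|X\cap J|\le k/B$, and $|J\cap N(K)|\le tk/B$ for all $K$ of size at most $t$, up to logarithmic factors. The splitting is guided by weights that track where the query lies.

Now let $t=\sqrt{k/B}$. The usual approximating polynomial reduces $J$ to random subsets of density $1/t$, at the price of requiring error about $e^{-t}$. On such a subset the series can be cut at depth about $t$, and each unexpanded factor involves about $t^2$ elements. Approximating these factors by polynomials takes degree $t^{3/2}$. Balancing $B=(k/B)^{3/4}$ gives $B=k^{3/7}$. Treating the factors recursively gives the exponent $\sqrt2-1$.

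The same argument works when the records are small sets and the query is arbitrary. For Theorem~\ref{thm:all} we reduce to that case by covering the query with a few sets that the records rarely meet.

\subsection{Related Work}

Hardt, Rothblum and Servedio~\cite{HRS} release all conjunctions in time $2^{\tO(d^{1/3})}$, but their guarantee is for most queries from a given distribution. Their bound for $k$-way marginals has the exponent $\sqrt k$. Chandrasekaran et al.~\cite{CTUW} work with nearly minimal databases, at a running time close to exponential in $d$. Ullman and Vadhan~\cite{UV} show that private synthetic data is hard to produce even for $k=2$. Our synopses are not synthetic data.

The closest results are the agnostic learners of Diakonikolas, Kane and Ren~\cite{DKR} and of Chen, Patel and Servedio~\cite{CPS}. The first of these makes the examples sparse by branching on frequent coordinates, and then uses polynomials. Branching of this kind also appears in~\cite{Bshouty,KS,GHRU}, and in the protocol of Babai, Frankl and Simon~\cite{BFS} for disjointness under product distributions. Our subroutine \thin{} is a weighted version of it. On its own it does not improve the exponent $\sqrt k$, since a query of size $k$ can meet even a sparse record in $k$ places.

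Bottesch, Gavinsky and Klauck~\cite{BGK} study the quantum communication complexity of disjointness under product distributions, and give the exponent $1/4$. Their lower bound shows that quantum protocols cannot reach the exponent in Theorem~\ref{thm:all}. Unlike acceptance probabilities, our approximants may be very large on rare records.

Our expansion is in the spirit of Whitney's broken circuit theorem and the improved Bonferroni inequalities~\cite{Whitney,Dohmen}. The potential arguments are those of multiplicative weights~\cite{Littlestone,HR}. Lemma~\ref{lem:nested} is a polynomial version of Ambainis's search with variable times~\cite{Ambainis}.

\section{Preliminaries}

\subsection{Notation}

We write $K+l$ for $K\cup\{l\}$. For weights $p$ on $[D]$ we write $p(N)=\sum_{l\in N}p_l$. The notation $\tO$ hides factors $\log^{O(1)}D$. Its constants may depend on $\gamma$, and in Section~\ref{sec:all} on $\alpha$. By padding, we assume that $D$ is larger than a suitable constant.

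\subsection{Differential Privacy}

Two databases of size $n$ are neighbors if they differ in one record. A mechanism $\mathcal M$ is \emph{$\eps$-differentially private} if $\Pr[\mathcal M(x)\in S]\le e^\eps\Pr[\mathcal M(x')\in S]$ for all neighbors $x,x'$ and all events $S$.

\begin{lemma}[\cite{DMNS}]\label{lem:laplace}
Suppose that $m$ predicates are chosen adaptively, and the average of each over the database is released with Laplace noise of scale $m/(\eps n)$. Then the interaction is $\eps$-differentially private.
\end{lemma}

\subsection{Marginals and Schemes}

Let $D=2d$ and identify $[D]$ with $[d]\times\{-1,1\}$. A record $e$ becomes the \emph{row} $X=\{(i,-e_i):i\in[d]\}$. The marginal $(S,\beta)$ becomes the \emph{query} $J=\{(i,\beta_i):i\in S\}$. It counts the rows on which
\[
h_J(X)=\one[X\cap J=\emptyset]
\]
equals $1$, and we say that such rows \emph{pass} $J$. From now on rows and queries are arbitrary subsets of $[D]$.

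Our algorithms access a distribution $\mu$ on rows through statistical queries~\cite{Kearns}. They name a predicate and receive its probability up to an additive tolerance. An algorithm has \emph{cost} $c$ if it runs in time $2^c$ and its tolerance is at least $2^{-c}$. All guarantees hold for every admissible sequence of answers.

\begin{definition}
A \emph{scheme} of precision $L$ and cost $c$ consists of two algorithms. The first has cost $c$, and outputs predicates $\phi_1,\dots,\phi_m$ (as circuits) and auxiliary data. The second reads this output and a query $J$. In time $2^c$ it returns reals $a_i$ with $\sum_i|a_i|\le2^c$ and
\[
\E_{X\sim\mu}\Big|h_J(X)-\sum_ia_i\phi_i(X)\Big|\le e^{-L}.
\]
It is a \emph{$(k,L)$-scheme for short queries} if this holds for all $\mu$ and all $|J|\le k$. It is a \emph{$(k,L)$-scheme for short rows} if this holds for all $J$ and all $\mu$ supported on rows with $|X|\le k$.
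\end{definition}

In both cases there is an exact scheme of cost $\tO(k)$, because
\begin{equation}\label{eq:exact}
h_J(X)=\sum_{K\subseteq J,\ |K|\le k}(-1)^{|K|}\one[K\subseteq X]\qquad\text{if }|X\cap J|\le k .
\end{equation}

\begin{lemma}\label{lem:apps}
Suppose that a scheme of precision $L$ and cost $c\ge L+\log D$ works for all $\mu$ and all queries in a class $\mathcal J$. Let $\alpha=e^{-L}$.
\begin{enumerate}
\item For $n\ge2^{O(c)}/\eps$, an $\eps$-differentially private mechanism running in time $n2^{O(c)}$ releases a synopsis that, with probability $0.99$, answers all of $\mathcal J$ with error $2\alpha n$.
\item In time $2^{O(c)}$, the functions $h_J$ with $J\in\mathcal J$ can be agnostically learned to excess error $O(\alpha)$, and ORs of $r\le1/\alpha$ of them can be PAC learned to error $O(r\alpha)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first part, let $\mu$ be the empirical distribution of the database. Run the first algorithm, and then estimate each $\E\phi_i$ to within $\alpha2^{-c}$. This takes $2^{O(c)}$ statistical queries. We answer them using Lemma~\ref{lem:laplace}, and halt if the time bound is exceeded. For the stated $n$, all answers are within tolerance with probability $0.99$. The estimate of $\sum_ia_i\E\phi_i$ is then within $2\alpha$ of $\E h_J$, for every $J\in\mathcal J$.

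For the second part we follow~\cite{KKMS}. Run the scheme on the distribution of the examples, answering its statistical queries from samples. Define the loss $\ell(f,0)=\max(f,0)$ and $\ell(f,1)=\max(1-f,0)$. It is convex and $1$-Lipschitz in $f$. Minimize the empirical loss over $f=\sum a_i\phi_i$ with $\sum|a_i|\le r2^c$ by linear programming, taking $r=1$ in the agnostic case. By a net argument, $2^{O(c)}$ samples give a minimizer of the true loss up to $\alpha$.

The loss of $h_J$ is its classification error, and the loss of $\sum_{i\le r}h_{J_i}$ is zero when the label is the OR of these functions. Their approximants have loss larger by at most $r\alpha$. Finally, thresholding $f$ at a uniform point of $[0,1]$ has expected error at most the loss of $f$, and a good threshold can be found from fresh samples.
\end{proof}

\subsection{Approximating Polynomials}

\begin{lemma}[\cite{KLS,BCWZ}]\label{lem:or}
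For all integers $g,L\ge1$ there is a real polynomial $P$ of degree $s=O(\sqrt{gL})$ with $|P(0)-1|\le e^{-L}$ and $|P(z)|\le e^{-L}$ for $z=1,\dots,g$.
\end{lemma}

Such a polynomial can be found by linear programming. Let $\chi:[D]\to[g]$ be any map. Apply $P$ to the number of classes of $\chi$ that meet $X\cap J$, and expand it as a multilinear polynomial in the bits $h_{J\cap\chi^{-1}(i)}$. For all $X$ this gives
\begin{equation}\label{eq:outer}
\Big|h_J(X)-\sum_{T\subseteq[g],\ |T|\le s}c_T\,h_{J\cap\chi^{-1}(T)}(X)\Big|\le e^{-L},\qquad \sum_T|c_T|\le2(2g+1)^s .
\end{equation}
The coefficients do not depend on $\chi$. The bound on them holds because M\"obius inversion gives $|c_T|\le2^{|T|+1}$.

\section{Local Inclusion--Exclusion}\label{sec:local}

\subsection{Local Cells}

A \emph{cell} is a set of rows, given by a circuit. When a cell is fixed, probabilities refer to $\mu$ conditioned on it. We write $Q(K)=\Pr[K\subseteq X]$ and $Q(l)=Q(\{l\})$.

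\begin{definition}
A \emph{decomposition} of loss $\delta$ and cost $c$ is an algorithm of cost $c$ that lists cells of mass at least $2^{-c}$, with some attached data. It comes with a procedure that, given $J$, \emph{selects} pairwise disjoint cells from the list in time $2^c$. The rows that pass $J$ and lie in no selected cell must have mass at most $\delta$.
\end{definition}

\begin{definition}\label{def:local}
Fix an integer $t$ and $\xi>0$. Suppose that a cell comes with a set $N(K)\subseteq[D]$ for every $|K|\le t$. The cell is \emph{$(\lambda,\Delta)$-local for $J$} if there are $\theta_l\in[0,1]$ with $\sum_{l\in J}\theta_l\le\lambda$ such that, for all $K\subseteq J$ with $|K|\le t$:
\begin{enumerate}
\item $Q(K+l)\le\theta_lQ(K)+2\xi$ for all $l\in J\setminus N(K)$;
\item $|J\cap N(K)|\le\Delta$ in the case of short queries, and $\Pr[|X\cap N(K)|>\Delta]\le\xi$ in the case of short rows.
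\end{enumerate}
\end{definition}

We prove the next theorem in Section~\ref{sec:cells}.

\begin{theorem}\label{thm:cells}
Let $1\le\lambda\le k\le D$, let $\Delta,t,L\ge1$, and let $\xi=2^{-x}$, where $t+L+\log_2(2D)\le x\le D^{O(1)}$. For short queries, and also for short rows, there is a decomposition of loss $e^{-L}$ and cost
\[
\tO\big(kL/\lambda+(k/\Delta+1)\,x\big)
\]
whose selected cells are $(30\lambda,\Delta)$-local for $J$.
\end{theorem}

In a local cell, inclusion--exclusion takes the following form.

\begin{lemma}\label{lem:expand}
Suppose that a cell is local for $J$, and let $S\subseteq J$. In time $D^{O(t)}$ we can compute an identity
\[
h_S(X)=\sum_{(K,S')}(-1)^{|K|}\,\one[K\subseteq X]\,h_{S'}(X)
\]
in which the sets $K\subseteq S$ are distinct, and every term is of one of two kinds:
\begin{itemize}
\item \emph{shallow}, with $|K|<t$ and $S'\subseteq S\cap N(K)$;
\item \emph{deep}, with $|K|=t$ and $Q(K)\le\prod_{l\in K}\theta_l+2t\xi$.
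\end{itemize}
\end{lemma}
\begin{proof}
Start from the term $(\emptyset,S)$. If a term $(K,S')$ has $|K|<t$ and $S'\not\subseteq N(K)$, take the least $l\in S'\setminus N(K)$. Since
\[
h_{S'}=h_{S'\setminus\{l\}}-\one[l\in X]\,h_{S'\setminus\{l\}},
\]
we may replace the term by $(K,S'\setminus\{l\})$ and $(K+l,S'\setminus\{l\})$. Repeat while this is possible.

Two different leaves of the resulting binary tree diverge at some $l$. This element lies in the set $K$ of one leaf and not of the other, so the sets $K$ are distinct. In particular there are at most $(D+1)^t$ leaves. An element $l$ is added to $K$ only when $l\notin N(K)$. The bound on $Q(K)$ thus follows from $t$ applications of the first condition in Definition~\ref{def:local}.
\end{proof}

\subsection{The Recursion}

\begin{lemma}\label{lem:step}
Let $0<\gamma\le1$ and $\gamma'=(1+\gamma)/(3+\gamma)$. Suppose that for all $k,L\ge1$ there are $(k,L)$-schemes for short queries of cost $\tO(k^\gamma L^{1-\gamma})$. Then there are such schemes of cost $\tO(k^{\gamma'}L^{1-\gamma'})$. The same holds for short rows.
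\end{lemma}
\begin{proof}
We may assume that $k\le D$, and by~\eqref{eq:exact} that $L\le k$. Put
\[
\rho=(k/L)^{1-\gamma'},\qquad \lambda=L\rho,\qquad B=k/\rho=k^{\gamma'}L^{1-\gamma'} .
\]
The choice of $\gamma'$ gives
\begin{equation}\label{eq:balance}
L\rho^{(1+\gamma)/2}=B .
\end{equation}
Let $g$ be the least power of two that is at least $\lambda$. Choose large constants $C_1,C_2,C_3$, in this order, and set
\[
s=\lceil C_1\sqrt{gL}\rceil,\quad t=\lceil C_2s\log D\rceil,\quad x=\lceil C_3t\log D\rceil,\quad \xi=2^{-x},\quad\Delta=t\rho .
\]
Then $s\ge L$. Also $s$, $t$ and $x$ are all $\tO(L\sqrt\rho)$, which is $\tO(B)$ by~\eqref{eq:balance}.

Apply Theorem~\ref{thm:cells} with loss $e^{-L-1}$. The cost is $\tO(k/\rho+x)=\tO(B)$. Our approximant will be zero outside the selected cells. It therefore suffices to approximate $h_J$ within $2e^{-L-2}$ in each selected cell.

\emph{The approximant.}
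Draw $\chi:[D]\to[g]$ from an $x$-wise independent family of size $D^{O(x)}$. Apply~\eqref{eq:outer} with error $e^{-L-2}$. Its coefficients have total size $D^{O(s)}$. Fix $T$ and write $A=\chi^{-1}(T)$. Expand $h_{J\cap A}$ by Lemma~\ref{lem:expand}, and drop the deep terms.

Consider a shallow term $(K,S')$. Let
\[
X'=X\cap N(K)\cap A,\qquad k'=\lceil2\Delta s/g\rceil+x ,
\]
and note that $h_{S'}(X)=h_{S'}(X')$. Let $\mathcal E$ be the event $K\subseteq X$. In the case of short rows, add the condition $|X'|\le k'$ to $\mathcal E$. We drop the term if the estimated probability of $\mathcal E$ is below $2\xi$. In the case of short queries, we also drop it if $|S'|>k'$. Otherwise we replace it by $(-1)^{|K|}\one_{\mathcal E}$ times the approximant of $h_{S'}(X')$ given by a $(k',x)$-scheme for the distribution of $X'$ conditioned on $\mathcal E$. This distribution depends only on the cell, $K$ and $A$, so all these schemes are built before $J$ is known.

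Finally, sum over $T$ with the coefficients $c_T$, and average over the whole family of maps $\chi$.

\emph{The error.}
We bound the error for a fixed $T$, averaged over $\chi$. Each element lies in $A$ with probability at most $s/g$, and $\sum_{l\in J}\theta_l\le30g$. Hence the deep terms contribute at most
\[
\sum_{K\subseteq J,\ |K|=t}(s/g)^t\prod_{l\in K}\theta_l+2t\xi D^t
\le\frac{(30s)^t}{t!}+2t\xi D^t\le2^{-t}+2t\xi D^t .
\]
For any fixed set $Y$ of size at most $\Delta$,
\[
\Pr_\chi[|Y\cap A|>k']\le\frac{\E\binom{|Y\cap A|}{x}}{\binom{k'+1}{x}}\le\frac{(\Delta s/g)^x}{(k'+2-x)^x}\le\xi .
\]
Apply this to $Y=J\cap N(K)$ for short queries, and to $Y=X\cap N(K)$ for short rows. By the second condition in Definition~\ref{def:local}, the restriction to size $k'$ causes error at most $2\xi$ for each $K$. Dropping a rare event $\mathcal E$, or using the inner scheme, causes error at most $3\xi$. The shallow terms have distinct sets $K$, so they contribute at most $5\xi(D+1)^t$.

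The error in the cell is thus at most
\[
e^{-L-2}+D^{O(s)}\big(2^{-t}+(2t+5)\,\xi\,(D+1)^t\big)\le2e^{-L-2},
\]
when $C_2$ and $C_3$ are large enough.

\emph{The cost.}
Since $ts=\tO(gL)$, we have $k'=\tO(L\rho)$. By~\eqref{eq:balance}, each inner scheme has cost
\[
\tO\big((L\rho)^\gamma(L\sqrt\rho)^{1-\gamma}\big)=\tO(B).
\]
There are $\exp(\tO(B))$ choices for the cell, $K$, $\chi$ and $T$. Each inner scheme is conditioned on an event of mass $\exp(-\tO(B))$ or more, so its statistical queries can be simulated at cost $\tO(B)$. The predicates we output are products of the indicator of a cell, $\one_{\mathcal E}$, and a predicate of an inner scheme applied to $X'$. Their coefficients have total size $\exp(\tO(B))$.
\end{proof}

\begin{theorem}\label{thm:schemes}
Fix $\gamma\in(\sqrt2-1,1]$. For all $k,L\ge1$ there are $(k,L)$-schemes of cost $\tO(k^\gamma L^{1-\gamma})$, both for short queries and for short rows.
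\end{theorem}
\begin{proof}
By~\eqref{eq:exact} the statement holds for $\gamma=1$, and for every $\gamma$ when $L\ge k$. For $L\le k$ the bound increases with $\gamma$. Repeated use of Lemma~\ref{lem:step} gives the exponents $1,\frac12,\frac37,\frac5{12},\dots$. The map $\gamma\mapsto(1+\gamma)/(3+\gamma)$ is a contraction of $[0,1]$ with fixed point $\sqrt2-1$, so a constant number of steps suffices.
\end{proof}

Together with Lemma~\ref{lem:apps}, this proves Theorem~\ref{thm:kway} and the first two parts of Theorem~\ref{thm:learn}.

\section{Finding Local Cells}\label{sec:cells}

We now prove Theorem~\ref{thm:cells}. In each of the two cases we describe a process that repeatedly splits cells for a fixed query $J$. Each row follows at most one path, so the selected cells are disjoint. The process consults $J$ only at a few points. The decomposition is the tree obtained by trying every outcome at these points, and the selection procedure follows the outcomes for $J$.

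We discard any cell whose estimated mass is below $2\omega$. Discarded cells then have mass at most $3\omega$, and the others have mass at least $\omega$. A loop that removes a fraction $f$ of a cell in each iteration runs at most $f^{-1}\ln(1/\omega)+1$ times.

Let $c$ be the claimed cost. We will bound the logarithm of the size of the tree by $\tO(c)\cdot\log\log(1/\omega)$. Taking $\log(1/\omega)=c\log^CD$ for a large constant $C$ then makes the total mass discarded in this way at most $e^{-L}/10$. Below we omit the factors $\log\log(1/\omega)$, which are $\tO(1)$. In the surviving cells we can estimate conditional probabilities to within $\exp(-\tO(c))$. Every comparison below leaves a gap to absorb this error.

\subsection{Short Queries}

Let $\theta=\lambda/k$ and $\tau=\theta/24$. A state consists of a cell, a set $U\subseteq[D]$ and weights $p$ on $[D]$. We maintain $J\subseteq U$. Initially the cell contains all rows, $U=[D]$, and every weight is $1/D$.

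The subroutine \thin{} (Algorithm~\ref{alg:thin}) makes the rows light on a given set. It uses the parameters
\[
P=\lceil(L+2)/\tau\rceil,\qquad R=\lceil C(L+\log D)\rceil ,
\]
where $C$ is a large constant.

\begin{algorithm}[h]
\caption{\thin$(N)$}\label{alg:thin}
\begin{algorithmic}
\REQUIRE a state, and a set $N$ with $p(N)\le3$
\FOR{$R$ rounds}
\STATE Compute $F$ with $\{l\in U:Q(l)>2\tau\}\subseteq F\subseteq\{l\in U:Q(l)>\tau\}$.
\WHILE{$J\cap F\ne\emptyset$}
\STATE \emph{Pin:} remove from the cell the rows that contain the least element of $J\cap F$.
\STATE Discard the cell if this is the $P$-th pin since the start of the whole process.
\STATE Recompute $F$.
\ENDWHILE
\STATE Set $U\leftarrow U\setminus F$.
\STATE Split off the rows with $p(X\cap U\cap N)\le\theta/2$, and \textbf{output} them as a new state.
\ENDFOR
\STATE Discard the remaining rows.
\end{algorithmic}
\end{algorithm}

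The rows removed by a pin do not pass $J$. After $F$ is deleted we have $\E\,p(X\cap U\cap N)\le6\tau=\theta/4$. So each round outputs at least half of its rows, and the last line discards at most a $2^{-R}$ fraction of the input.

Each pin removes at least a $\tau$ fraction of its cell. The cells that undergo their $i$-th pin are disjoint. Over the whole process, the rows that survive $P$ pins therefore have mass at most $(1-\tau)^P\le e^{-L-2}$.

A single call \thin$([D])$ from the initial state does not use the bound on $|J|$. It already gives the following, which we need in Section~\ref{sec:all}.

\begin{lemma}\label{lem:sparse}
For $1/D\le\theta\le1$ and $1\le L\le D$ there is a decomposition of loss $e^{-L}$ and cost $\tO(L/\theta)$, valid for all $\mu$ and $J$, with the following property. Each cell has a set $U$ such that all its rows satisfy $|X\cap U|\le\theta D$, and $J\subseteq U$ if the cell is selected.
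\end{lemma}

The full process calls \thin$([D])$ and then applies \settle{} (Algorithm~\ref{alg:settle}) to each output.

\begin{algorithm}[h]
\caption{\settle}\label{alg:settle}
\begin{algorithmic}
\REQUIRE a state
\STATE For all $|K|\le t$, compute a set $N(K)\subseteq U$ that contains every $l\in U$ with $Q(K+l)>\theta Q(K)+2\xi$, and only elements with $Q(K+l)>\theta Q(K)+\xi$.
\WHILE{some $K$ has $p(N(K))>1$}
\STATE Choose $N\subseteq N(K)$ with $1<p(N)\le3$.
\STATE \emph{Row step:} split off the rows with $p(X\cap N)>\theta$. Apply \thin$(N)$ to them, and apply \settle{} to each output.
\STATE Recompute the sets $N(K)$ for the remaining rows.
\ENDWHILE
\IF{some $K$ has $|J\cap N(K)|>\Delta$}
\STATE \emph{Query step:} apply \thin$(N(K))$. In each output, double $p$ on $N(K)$ and apply \settle.
\ELSE
\STATE Select the cell.
\ENDIF
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:cells} for short queries]
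Weights are doubled only on sets of weight at most $1$, so they always lie in $[1/D,2]$. In particular, the set $N$ in a row step exists. A selected cell is $(\lambda,\Delta)$-local for $J$ with $\theta_l=\theta$, because $J\subseteq U$.

A query step doubles the weights of more than $\Delta$ elements of $J$. Hence a path has at most $m=\lfloor k\log_2(2D)/\Delta\rfloor$ query steps, and we cut the tree off after this many.

To count row steps, consider the \emph{load} $p(X\cap U)$ of a row. It is at most $\theta/2$ after the first call to \thin. A query step raises it by at most $\theta/2$, since the row is thinned on $N(K)$ before the weights are doubled. A row step lowers it by more than $\theta/2$, since $p(X\cap U\cap N)$ falls from more than $\theta$ to at most $\theta/2$. The load is nonnegative, so a path has at most $m+1$ row steps. It thus has at most $2m+2$ calls to \thin.

The loss is at most $e^{-L-2}+(2m+2)2^{-R}+e^{-L}/10\le e^{-L}$.

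It remains to bound the size of the tree. In a row step,
\[
\E\big[\one[K\subseteq X]\;p(X\cap N)\big]=\sum_{l\in N}p_l\,Q(K+l)>\theta Q(K)+\xi .
\]
Since $p(X\cap N)\le3$, the rows split off form at least a $\xi/3$ fraction of the cell. So the loop in \settle{} has $\exp(\tO(x))$ iterations. A path is specified by the following data:
\begin{itemize}
\item for each row step or query step, the iteration of the loop or the set $K$, using $\tO(x)$ bits;
\item for each call to \thin, the round in which the path leaves it;
\item the outcomes of at most $P+(2m+2)R$ tests of $J\cap F$, each of which is an element of $[D]$ or ``empty''.
\end{itemize}
This amounts to $\tO(P+(m+1)x)$ bits, which is the claimed cost. Each node of the tree takes $D^{O(t)}$ statistical queries, and membership in its cell is decided by replaying the path.
\end{proof}

\subsection{Short Rows}

Here the weights track the row instead of the query. We prove a slightly more precise statement, which is used again in Section~\ref{sec:all}.

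\begin{lemma}\label{lem:rows}
Fix a constant $\eta\in(0,1]$, and take parameters as in Theorem~\ref{thm:cells}. If $\mu$ is supported on rows of size at most $k$, there is a decomposition with the loss and cost stated there and the following property. Each selected cell has positive weights $q$, a set $Z$, and sets $N(K)$ for $|K|\le t$, such that:
\begin{enumerate}
\item[(a)] $\sum_{l\in J}Q(l)\le2\lambda$;
\item[(b)] $\E|X\cap Z|\le q(Z)\le\lambda$, and $q_l\le(1+3\eta)Q(l)+\xi$ for $l\notin Z$;
\item[(c)] $Q(K+l)\le(1+2\eta)q_lQ(K)+2\xi$ for $l\notin N(K)$;
\item[(d)] $\Pr[|X\cap N(K)|>\Delta]\le\xi$.
\end{enumerate}
\end{lemma}
\begin{proof}
A state is a cell together with weights $q$, which are initially $1/D$. In a state, compute sets with
\begin{gather*}
\{l:q_l>(1+3\eta)Q(l)+\xi\}\subseteq Z\subseteq\{l:q_l>(1+3\eta)Q(l)\},\\
\{l:E_K(l)>2\xi\}\subseteq N(K)\subseteq\{l:E_K(l)>\xi\},
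\end{gather*}
where $E_K(l)=Q(K+l)-(1+2\eta)q_lQ(K)$. Call a row \emph{heavy} on $N$ if $|X\cap N|>(1+\eta)q(N)+\eta\Delta/4$. Perform the first of the following steps that applies. After either of the first two, we recompute the sets and continue with the remaining rows.
\begin{enumerate}
\item If $q(Z)>\lambda$, split off the rows with $|X\cap Z|\le q(Z)/(1+2\eta)$. They form a new state, in which $q$ is divided by $1+\eta$ on $Z$. By Markov's inequality they are at least an $\eta/4$ fraction of the cell.
\item If for some $K$ the estimated fraction of rows heavy on $N(K)$ is at least $\xi/(2D)$, split them off. They form a new state, in which $q$ is multiplied by $1+\eta$ on $N(K)$.
\item Suppose that, for some $i\le k$, the estimated probability that the $i$-th smallest element of $X$ lies in $J$ is at least $1.5\lambda/k$. Split the cell according to the value of this element, which may be absent. Remove the parts in which it lies in $J$. The other parts are new states.
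\item Otherwise select the cell.
\end{enumerate}
Step 3 removes at least a $\lambda/k$ fraction of the cell, and the removed rows do not pass $J$. We discard a cell after $\lceil(L+2)k/\lambda\rceil$ such steps on its path. As before, this loses mass at most $e^{-L-2}$.

To count the other steps, define
\[
\Phi(X)=\sum_{l\in X}\ln(1/q_l)+\sum_{l\in[D]}q_l .
\]
It is nonnegative, and initially at most $k\ln D+1$. In particular the weights stay polynomially bounded. We use $\eta/(1+\eta)\le\ln(1+\eta)\le\eta$. For a row split off in step 1, $\Phi$ decreases by at least
\[
\frac{\eta}{1+\eta}\big(q(Z)-(1+\eta)|X\cap Z|\big)\ge\eta^2\lambda/6 .
\]
For a row split off in step 2, with $N=N(K)$, it decreases by at least
\[
\frac{\eta}{1+\eta}\big(|X\cap N|-(1+\eta)q(N)\big)\ge\eta^2\Delta/8 .
\]
So a path enters $\tO(k/\lambda)$ states by step 1 and $\tO(k/\Delta)$ states by step 2. A state has $O(\log(1/\omega))$ children by step 1, $\exp(\tO(x))$ children by step 2, and at most $k(D+1)$ children by step 3. This gives the claimed cost.

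In a selected cell, (a) holds because step 3 does not apply, (b) holds because step 1 does not apply, and (c) holds by definition. For (d), suppose that $N=N(K)$ is nonempty. Less than a $\xi/D$ fraction of the rows are heavy on $N$, so
\[
(1+2\eta)q(N)Q(K)+\xi<\E\big[\one[K\subseteq X]\,|X\cap N|\big]\le\big((1+\eta)q(N)+\eta\Delta/4\big)Q(K)+\xi .
\]
Hence $q(N)<\Delta/4$, and every row that is not heavy has $|X\cap N|\le\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cells} for short rows]
Apply Lemma~\ref{lem:rows} with $\eta=1$, and put $\theta_l=\min(1,3q_l)$. By (a) and (b), $\sum_{l\in J}\theta_l\le3(\lambda+8\lambda+\xi D)\le30\lambda$. The conditions of Definition~\ref{def:local} follow from (c), (d) and $Q(K+l)\le Q(K)$.
\end{proof}

\section{Marginals of Unbounded Width}\label{sec:all}

In this section $\alpha\in(0,1/4)$ is a constant. We reduce arbitrary queries to the scheme for short rows.

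\subsection{Covering the Query}

A query that many rows pass can be covered by a few sets that the rows rarely meet.

\begin{lemma}\label{lem:cover}
Let $\mu$ be supported on rows of size at most $u\le D$. Let $1\le B\le u$ and $1/D\le\tau\le1$. There is a decomposition of loss $3\alpha$ and cost $\tO(B)$ in which each cell has a set $V$ and a dictionary of $\tO(D)$ sets, with the following properties.
\begin{enumerate}
\item Every row of the cell has $|X\cap V|=O(\tau D)$.
\item If the cell is selected, we can find $\tO(1/\tau)$ dictionary sets $N_i$ that cover $J\setminus V$ and satisfy $\E\sum_i|X\cap N_i|=\tO(u/B)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:rows} with $k=u$, $t=1$, $\eta=\alpha/20$, $\lambda=\Delta=u/B$, $\xi=D^{-5}$ and loss $\alpha$. Fix a cell. Choose $F\subseteq[D]\setminus Z$ so that it contains every $l\notin Z$ with $Q(l)>2\tau$, and only elements with $Q(l)>\tau$. Let $V=[D]\setminus(F\cup Z)$.

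For $c,l\in F$, put
\[
r_c(l)=\frac{Q(\{c,l\})}{Q(c)Q(l)}\le\frac1\tau .
\]
For $0\le j\le\log_2(1/\tau)$, choose $N_j(c)\subseteq F\cap N(\{c\})$ so that it contains every element of this set with $r_c(l)\ge2^j$, and only elements with $r_c(l)\ge2^{j-1}$. The dictionary consists of these sets and $Z$.

Write $w(S)=\sum_{l\in S}Q(l)$. By (d), $\E[\,|X\cap N(\{c\})|\mid c\in X]\le2\Delta$. Therefore
\begin{equation}\label{eq:mass}
w(N_j(c))\le4\Delta\,2^{-j}.
\end{equation}
By (b) and (c), every $l\in F\setminus N(\{c\})$ has $r_c(l)\le1+\alpha/2$.

Let $S\subseteq F$ be nonempty, and suppose that at least an $\alpha$ fraction of the cell passes $S$. By the Cauchy--Schwarz inequality, $\E|X\cap S|^2\ge w(S)^2/(1-\alpha)$. So some $c\in S$ has
\[
\sum_{l\in S}Q(l)\,r_c(l)\ge(1+\alpha)\,w(S).
\]
The elements with $r_c(l)\le1+\alpha/2$ contribute at most $(1+\alpha/2)w(S)$ to this sum. The others lie in $N(\{c\})$. Group them dyadically by $r_c(l)$, and let $\ell=\log_2(2D)$. For some $j$ we obtain
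\[
f:=\frac{w(S\cap N_j(c))}{w(S)}\ge\frac{\alpha\,2^{-j}}{4\ell}.
\]
By~\eqref{eq:mass} and $2^{-j}\ge\tau$, this set satisfies
\begin{equation}\label{eq:greedy}
f\ge\alpha\tau/(4\ell),\qquad w(N_j(c))\le16\,\ell\Delta f/\alpha .
\end{equation}

Starting from $S=J\cap F$, repeatedly find a dictionary set satisfying~\eqref{eq:greedy} and remove it from $S$. We relax the constants by a factor of two to allow for estimation error. If no such set exists, then less than an $\alpha$ fraction of the cell passes $J$, and we do not select the cell.

Each step multiplies $w(S)$ by $1-f$, and $\tau\le w(S)\le D$ while $S$ is nonempty. The values $f$ therefore sum to $O(\log D)$. By~\eqref{eq:greedy} we use $\tO(1/\tau)$ sets, of total weight $\tO(\Delta)$. We add $Z$ to the cover, which costs at most $\Delta$ by (b).

Finally, $\E|X\cap V|\le2\tau D$. Remove from the cell the rows with $|X\cap V|>2\tau D/\alpha$. This loses at most an $\alpha$ fraction, and changes the expectations above by at most a constant factor.
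\end{proof}

\subsection{Searching a Cover}

The next lemma gives a bounded polynomial for searching many lists of small total length.

\begin{lemma}\label{lem:nested}
For every integer $S\ge2$ there is a polynomial $G$ in variables $a_{ij},y_{ij}$, for $i,j\in[S]$, with the following properties. It has degree $s=O(\sqrt S\log^3S)$. Its coefficients have total size $S^{O(s)}$ and can be computed in time $S^{O(s)}$. Suppose that $a_{ij}=\one[j\le n_i]$ for integers $n_i\ge0$, and that $y_{ij}\le a_{ij}$ are bits. Then $|G|\le1$. If moreover $\sum_in_i\le S$, then $|G-\one[y=0]|\le\alpha$.
\end{lemma}
\begin{proof}
Let $\Psi_m$ be the polynomial of degree $m-1$ defined by
\[
\Psi_m(\sin^2\vartheta)=\Big(\frac{\sin m\vartheta}{m\sin\vartheta}\Big)^2 .
\]
Its coefficients have total size at most $6^m$. On $[0,1]$ it takes values in $[0,1]$, and it satisfies $1-m^2z\le\Psi_m(z)\le1/(m^2z)$. The lower bound follows from $\Psi_m(0)=1$ and Markov's inequality for derivatives. Let $b=\lceil C\log S\rceil$ for a large constant $C$.

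Fix a power of two $v\le S$, and put $A=S/v$ and $R=64A$. Define
\[
w_i=1-\Psi_{\lceil\sqrt{2v}\rceil}\Big(\frac1v\sum_{v\le j<2v}y_{ij}\Big),\qquad W=\sum_iw_i,\qquad a=\sum_ia_{iv},
\]
where $j$ ranges over $[S]$. Then $w_i=0$ if the bits in its sum all vanish, and $w_i\in[1/2,1]$ otherwise. Also $W\le a\le S$, and $a\le A$ when $\sum_in_i\le S$.

Let $m=\lceil2\sqrt R\rceil$ and $P_v=\Psi_m(W/R)^b$. If $a\le R$, then $P_v\in[0,1]$ and $|P_v-\one[W=0]|\le2^{-b}$. In all cases $|P_v|\le(6S)^{mb}$.

If $v\le64$ then $a\le R$ always holds, and we set $G_v=P_v$. Otherwise let $z=\Psi_{\lfloor\sqrt v/2\rfloor}(a/S)$. We have $z\ge3/4$ when $a\le A$, and $z\le1/4$ when $a>R$. Let $H(z)$ be the probability of at least $\kappa/2$ heads in $\kappa=\lceil8mb\ln(6S)\rceil$ tosses of a coin with bias $z$. By Hoeffding's inequality, $H(z)$ is within $(6S)^{-mb}$ of $1$ in the first case, and of $0$ in the second. Set $G_v=P_vH(z)$.

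In all cases $|G_v|\le1$. When $\sum_in_i\le S$, we have $|G_v-\one[W=0]|\le2^{1-b}$. The degree of $G_v$ is $O(\sqrt S\,b\log S)$. Take $G=\prod_vG_v$. The bounds on the coefficients follow by expanding the compositions.
\end{proof}

\subsection{Putting It Together}

\begin{theorem}\label{thm:dense}
Fix $\gamma\in(\sqrt2-1,1/2)$, and let $B=D^{(1-\gamma)/(5-6\gamma)}$. There is a scheme of cost $\tO(B)$ and error $O(\alpha)$ that works for all $\mu$ and all $J$.
\end{theorem}
\begin{proof}
Note that $B^4\le D\le B^5$. We apply three decompositions, each inside the cells of the previous one.

First use Lemma~\ref{lem:sparse} with $\theta=1/B$, and replace each row by its intersection with $U$. The rows now have size at most $D/B$. Next use Lemma~\ref{lem:cover} with $\tau=B^3/D$. This gives a list $\cL_1$ of sets, and a set $V_1$ that meets each row in $O(B^3)$ elements. Finally use Lemma~\ref{lem:cover} inside $V_1$, for the rows $X\cap V_1$, with $\tau=B^{-2}$. This gives a list $\cL_2$, and a set $V_2\subseteq V_1$ that meets each row in $O(D/B^2)$ elements. Add $V_2$ to $\cL_1$.

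In each selected cell the two lists cover $J$. By Markov's inequality, all but an $O(\alpha)$ mass of the rows in selected cells satisfy the second bound in each line below:
\begin{align*}
|\cL_1|&=\tO(D/B^3), & \sum_{N\in\cL_1}|X\cap N|&\le\Lambda_1=\tO(D/B^2),\\
|\cL_2|&=\tO(B^2), & \sum_{N\in\cL_2}|X\cap N|&\le\Lambda_2=\tO(B^2).
\end{align*}
Here $\Lambda_1$ and $\Lambda_2$ do not depend on $J$. Call these rows \emph{good}. We approximate $h_J$ by zero outside the selected cells, and work in one selected cell.

For $\cL_2=(N_1,N_2,\dots)$, apply Lemma~\ref{lem:nested} with $S=\tO(B^2)$ and $n_i=|X\cap N_i|$. Let $y_{ij}$ indicate that the $j$-th smallest element of $X\cap N_i$ lies in $J$. Each variable is a sum of predicates of the form ``$l$ is the $j$-th smallest element of $X\cap N$'', where $N$ is a dictionary set. There are $D^{O(1)}$ such predicates, and they do not depend on $J$. We obtain a polynomial $G_2$ of degree $\tO(B)$ in them.

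For $\cL_1$, let $g=\lceil D^2/B^8\rceil$, and merge the sets into $g$ groups. Each group is a union of $\tO(B^5/D)$ sets. Cut the intersection of $X$ with the $i$-th group into consecutive runs $Y_{i1},\dots,Y_{in_i}$ of length $\lceil\Lambda_1/g\rceil=\tO(B^6/D)$, the last of which may be shorter. Put $Y_{ij}=\emptyset$ for $j>n_i$. A good row has at most $2g$ nonempty runs. Apply Lemma~\ref{lem:nested} with $S=2g$ and $y_{ij}=1-h_J(Y_{ij})$, and call the result $G_1$.

We have $|G_1|,|G_2|\le1$ on all rows, and $|G_1G_2-h_J|\le2\alpha$ on good rows. It remains to replace $G_1$ by a combination of predicates that do not depend on $J$.

Expand $G_1$ in the variables $a_{ij}$ and $h_J(Y_{ij})$. Its degree is $\tO(\sqrt g)=\tO(D/B^4)$, and its coefficients have total size $\exp(\tO(D/B^4))$. Each monomial has the form $\phi(X)\,h_J(Y)$, where $\phi$ is a predicate and $Y\subseteq X$ is a union of $\tO(D/B^4)$ runs. Thus $|Y|=\tO(B^2)$.

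Both $\phi$ and the map $X\mapsto Y$ are specified by naming $\tO(D/B^4)$ groups and as many indices. This takes $\tO(B)$ bits. For each such specification, build in advance the scheme of Theorem~\ref{thm:schemes} for short rows, for the distribution of $Y$ in the cell. Use precision $L=\tO(D/B^4)$, large enough that $e^{-L}$ times the total size of the coefficients is at most $\alpha$. By the choice of $B$, each scheme has cost
\[
\tO\big(B^{2\gamma}(D/B^4)^{1-\gamma}\big)=\tO(B).
\]
Substituting these approximants into $G_1$ gives $\tilde G_1$ with $\E|\tilde G_1-G_1|\le\alpha$. Since $|G_2|\le1$, the product $\tilde G_1G_2$ is within $\alpha$ of $G_1G_2$ in expectation. Summed over the selected cells, the error is $O(\alpha)$. The number of predicates, the total size of the coefficients and the running time are all $\exp(\tO(B))$.
\end{proof}

As $\gamma$ tends to $\sqrt2-1$, the exponent $(1-\gamma)/(5-6\gamma)$ tends to $(10+\sqrt2)/49<0.233$. Rescaling $\alpha$ and applying Lemma~\ref{lem:apps} proves Theorem~\ref{thm:all} and the last part of Theorem~\ref{thm:learn}.

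\section{Conclusion}

The exponent $\sqrt k$ is forced when the measurements are fixed in advance, but it is not inherent in releasing marginals or in learning conjunctions. We have no reason to believe that $\sqrt2-1$ is optimal. Our recursion loses only because $\E|X\cap J|$ can remain large in a local cell, and it would be interesting to know whether an exponent $k^{o(1)}$ is possible.

Our results have two limitations. First, the factor $\log^{O(1)}d$ in Theorem~\ref{thm:kway} means that we gain nothing for constant $k$. In particular, we do not settle whether the optimal worst-case error can be reached in time polynomial in $d^k$, which is the regime of~\cite{DNT}. Second, Theorem~\ref{thm:all} is proved only for constant $\alpha$, because Lemma~\ref{lem:cover} rests on a second moment argument. Extending it to inverse polynomial $\alpha$ would give the same running time for learning DNF formulas of polynomial size.

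\end{document}
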